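\documentclass[letterpaper,10pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lead}{lead}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\title{Curves of Every Genus With Many Rational Points Over a Fixed Number Field}
\author{Claude}
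\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G30 (primary), 14G05, 11G10, 11H06, 14H30 (secondary)}
\keywords{Rational points; Mordell--Weil rank; Golod--Shafarevich towers; Geometry of numbers}

\begin{document}

\begin{abstract}
Over a fixed number field, the classical constructions of curves of large genus $g$ give about $8g$ rational points and Jacobians of rank about $4g$. We show that both constants can be made arbitrarily large by enlarging the field once, independently of $g$. More precisely, for every real number $A$ there is a number field $K$ over which, for every $g\geq 1$, there is a curve of genus $g$ whose rational points generate a subgroup of rank at least $Ag$ in its Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

A curve of genus at least $2$ over a number field $K$ has finitely many rational points, and its Jacobian has finite rank. (In this article curves are smooth, projective, and geometrically connected.) For a single curve, both numbers can be made as large as we please by enlarging $K$. It is much harder to make them large when $K$ stays fixed and the genus grows. Put
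\[
B(K,g)\coloneqq\sup\{\#C(K)\mid C\text{ is a curve of genus $g$ over }K\}.
\]
The known lower bounds for $B(K,g)$, and for the rank, are linear in $g$ with a small absolute slope. We study whether any absolute bound on the slope exists.

\begin{question}\label{q}
Let $A$ be a real number. Is there a single number field $K$ over which there are curves of arbitrarily large genus $g$ with at least $Ag$ rational points? Is there one over which there are such curves with Jacobian of rank at least $Ag$?
\end{question}

\subsection{History}
Caporaso, Harris, and Mazur \cite{CHM97} showed that a conjecture of Lang makes $B(K,g)$ finite, and in \cite{CHM95} they asked how large it is. The first half of Question~\ref{q} is an asymptotic form of their problem, and the second half goes back to N\'eron's constructions of Jacobians of rank about $3g$.

Mestre found curves of every genus over $\QQ$ with $8g+12$ points. Shioda \cite{Shi} improved this to $8g+16$ points and rank $4g+7$, and Suresh \cite{Sur} reached $8g+32$ points and rank $4g+15$ when $g\geq 8$ and $g\equiv2\pmod 3$. If the field may depend on $g$, there are infinite families with $16(g+1)$ points, due to Brumer and Mestre (see \cite{Cap}), and with rank $6g$ when $g+1$ is an odd prime \cite{Sur}. We know of no earlier construction over a fixed number field in which the slope is arbitrarily large.

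The analogue for points over finite fields is well understood. Serre \cite{Ser} used class field towers to obtain a slope that tends to infinity with the size of the field. Elkies, Howe, Kresch, Poonen, Wetherell, and Zieve \cite{E+} then filled in the missing genera by taking double covers of the curves in a tower. We follow the same two steps.

Over number fields, it was long unknown whether even one rational point can split completely in an infinite \'etale tower of curves \cite{FKV}, \cite[Problem 1.9]{DF}. Keller and Pagano \cite{KP} and Chenal \cite{Che} recently constructed such towers over $\QQ$ by the Golod--Shafarevich method. The first half of our Section~\ref{sec:tower} is a variant of their construction. One split point on a base of genus $g_0$ gives a slope of only $1/(g_0-1)$, so we must split many more points than the genus. For this we impose deep relations, a technique of Golod and Wilson \cite{Wil} that Hajir, Maire, and Ramakrishna \cite{HMR} developed for towers of number fields.

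\subsection{Overview of results}
We answer both parts of Question~\ref{q} affirmatively. One sequence of curves does both, and it contains a curve of every genus.

\subsubsection{Sketch of proof}
We begin with covers $Y\to\PP^1_\QQ$ of $2$-power degree $N$ branched over $2b$ fixed points, so that $Y$ has genus about $bN/2$. We choose $M$ rational points of $\PP^1$, with $M/b$ large. The Galois group acting on their fibers has far fewer than $b$ generators. Killing a deep subgroup of it therefore leaves an infinite tower, and all $MN$ points in these fibers become rational over a field that does not depend on $N$.

To reach every genus we pass to double covers $w^2=f$ of $Y$. Over a finite field, a suitable twist splits half of the points. Here we instead arrange that the values of $f$ at our points lie in a finite set independent of $N$, and adjoin the square roots of that set. We find $f$ by counting lattice points in a box in the space of Taylor coefficients at infinity. A shattering lemma then lets us prescribe the degree of $f$ exactly. Finally, we make the double cover acquire nodes at a few auxiliary primes, which shows that most of its points are independent in the Jacobian.

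\subsection{Results on rational points and ranks}
\subsubsection{Theorem statements}
For a curve $C$ over $K$ with Jacobian $J$, let $\rho(C/K)$ be the rank of the subgroup of $J(K)$ generated by the classes $[P-Q]$ with $P,Q\in C(K)$. It is at most $\#C(K)$, and at most the rank of $J(K)$.

\begin{theorem}\label{main}
For every $A>0$ there is a number field $K$ with the following property. For every $g\geq1$ there is a curve $C$ of genus $g$ over $\QQ$ such that
\[
\rho(C/K)\geq Ag.
\]
In particular, $B(K,g)\geq Ag$ for every $g\geq 2$.
\end{theorem}

The rank records of N\'eron, Shioda, and Suresh hold for infinitely many curves of each genus. So does ours.

\begin{corollary}\label{infinite}
For every $A>0$ there is a number field $K$ such that, for every $g\geq8$, infinitely many geometrically nonisomorphic curves of genus $g$ over $K$ have Jacobian of rank at least $Ag$.
\end{corollary}

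Along the way we obtain the number field counterpart of Serre's towers.

\begin{theorem}\label{towerthm}
For every $A>0$ there are a number field $K$, a curve $X_0$ of genus $g_0\geq2$ over $K$, and an infinite tower $\cdots\to X_2\to X_1\to X_0$ of \'etale double covers of curves over $K$, such that at least $Ag_0$ points of $X_0(K)$ split completely in every $X_n$.
\end{theorem}

\subsubsection{Observations}
The field $K$ depends on $A$ and is enormous. We do not decide whether $B(K,g)/g$ is unbounded for one fixed $K$. Theorem~\ref{main} supplies one curve in each genus, so it does not improve the records for infinite families of curves with many points. Our Jacobians of large genus are not simple, and those of a given genus in Corollary~\ref{infinite} share an isogeny factor.

\section{Setup}\label{sec:setup}

Fix an integer $\mu\geq1$, which will be a large multiple of $A$. For a power of two $b$, put
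\[
M\coloneqq\mu b,\qquad S\coloneqq\{\text{primes }p\leq 84b+M\},\qquad s\coloneqq\#S+1.
\]
Chebyshev's bound gives $s=O_\mu(b/\log b)$. We may therefore fix $b\geq 128$ such that
\begin{equation}\label{small}
s+1\leq b/100.
\end{equation}
Let $t$ be the coordinate on $\PP^1$, let $z\coloneqq1/t$, and define
\[
\Delta_k\coloneqq(t-k)^2-16b^2\quad(1\leq k\leq b),\qquad \Delta\coloneqq\prod_k\Delta_k,\qquad t_i\coloneqq80b+i\quad(1\leq i\leq M).
\]
The $2b$ roots $k\pm4b$ of $\Delta$ are distinct integers of absolute value at most $5b$. These roots and the $t_i$ remain pairwise distinct modulo every prime outside $S$. Let $U\coloneqq\PP^1_\QQ\setminus\{\Delta=0\}$; note that $\infty\in U$.

\begin{definition}
Let $Y$ be a curve over $\QQ$ and let $t\colon Y\to\PP^1_\QQ$ be a Galois cover whose group $G$ is a $2$-group. We call the cover \emph{admissible} if:
\begin{enumerate}
\item[(A1)] it is \'etale over $U$, with ramification index $2$ over each root of $\Delta$;
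\item[(A2)] the fixed field of the Frattini subgroup of $G$ is $\QQ(t,\sqrt{\Delta_1},\dots,\sqrt{\Delta_b})$;
\item[(A3)] the fiber over $\infty$ consists of rational points, and over $\QQ_2$ the cover is trivial above the rigid disc $|z|_2<1$.
\end{enumerate}
\end{definition}

Let $Y$ be admissible of degree $N$. By the Riemann--Hurwitz formula its genus $g_Y$ satisfies
\begin{equation}\label{genus}
2g_Y-2=(b-2)N.
\end{equation}
Write $\infty_1,\dots,\infty_N$ for the points above $\infty$, and $F$ for their sum. For $u\in\QQ(Y)$, let $u_\nu\in\QQ((z))$ be the expansion of $u$ at $\infty_\nu$. Let $\cY$ be the normalization of $\PP^1_\ZZ$ in $Y$, and let $R$ be the integral closure of $\ZZ[t]$ in $\QQ(Y)$.

\begin{lemma}\label{integral}
Let $Y$ be admissible.
\begin{enumerate}
\item For every prime $p$, the pullback of $\cY$ to $\Spec\ZZ_p[[z]]$ is a disjoint union of $N$ copies of $\Spec\ZZ_p[[z]]$.
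\item The map $\cY\to\PP^1_\ZZ$ is \'etale away from $\Delta=0$.
\item For $p\notin S$, the ring $R[1/\Delta]\otimes\overline{\FF}_p$ is a domain.
\item A function $u\in\QQ(Y)$ with no poles outside $F$ lies in $R$ if and only if $u_\nu\in\ZZ((z))$ for all $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\in\QQ(Y)$ be integral over $\ZZ[z]$. We claim that $h_\nu\in\ZZ_p[[z]]$ for all $\nu$ and $p$.

If $p=2$, then (A3) shows that $h_\nu$ converges on the open unit disc. It is bounded by $1$ there, so its coefficients lie in $\ZZ_2$.

If $p$ is odd, let $L\coloneqq\ZZ_p[[z]][1/p]$, a principal ideal domain. The cover pulls back to a $G$-torsor over $L$ that is trivial at $z=0$. Suppose the torsor is nontrivial. Its monodromy group then has a quotient of order $2$, which gives a nonsquare $v\in L^\times$ with $v(0)$ a square in $\QQ_p$. But $v/v(0)$ lies in $1+z\ZZ_p[[z]]$ and so is a square, a contradiction. Hence the torsor is trivial and $h_\nu\in L$. Since $h_\nu$ is integral over $\ZZ_p[[z]]$, the claim follows.

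Thus $\QQ(Y)$ splits completely over the fraction field of $\ZZ_p[[z]]$. Normalization commutes with the regular base change $\ZZ[z]\to\ZZ_p[[z]]$, which gives (1). By (1), the cover is \'etale over the generic point of each closed fiber of $\PP^1_\ZZ$. So (A1) and purity of the branch locus give (2).

By (2), the ring in (3) is a $G$-torsor over the smooth ring $\overline{\FF}_p[t,1/\Delta]$. Such a torsor is connected as soon as its quotient by the Frattini subgroup is. That quotient is obtained by adjoining the $\sqrt{\Delta_k}$, which are independent for $p\notin S$. This proves (3).

If $u\in R$, then $z^Du$ is integral over $\ZZ[z]$ for large $D$, and the claim gives $u_\nu\in\ZZ((z))$. Conversely, if every $u_\nu$ lies in $\ZZ((z))$, then the characteristic polynomial $\prod_\nu(X-u_\nu)$ has coefficients in $\QQ[t]\cap\ZZ((z))=\ZZ[t]$. This proves (4).
\end{proof}

\section{A tower with many split fibers}\label{sec:tower}

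The goal of this section is the following proposition.

\begin{proposition}\label{tower}
There are a number field $K_0$ and a tower of admissible covers $Y_N$ of degree $N$, one for each power of two $N\geq2^b$, such that every point of $Y_N$ above $t_1,\dots,t_M$ is rational over $K_0$.
\end{proposition}

We build the Galois group of the tower in three steps:
\begin{itemize}
\item in Section~\ref{sec:patch}, we construct covers over $\QQ_2$ that are trivial near $\infty$;
\item in Section~\ref{sec:descend}, we single out covers that descend to $\QQ$;
\item and in Section~\ref{sec:cut}, we split the fibers over the $t_i$ and check that the group is still infinite.
\end{itemize}

Fix an embedding $\overline{\QQ}\subset\overline{\QQ}_2$. Let $\pi$ be the maximal pro-$2$ quotient of $\pi_1(U_{\overline{\QQ}},\infty)$. It is topologically generated by $2b-1$ elements $x_1,\dots,x_{2b-1}$. Let $G_S$ be the Galois group of the maximal pro-$2$ extension of $\QQ$ unramified at the primes outside $S$. Its Frattini quotient corresponds to $\QQ(\sqrt{-1},\sqrt p: p\in S)$, so $G_S$ has $s$ topological generators $\sigma_1,\dots,\sigma_s$. All normal subgroups below are understood to be closed.

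\subsection{Patching at the prime 2}\label{sec:patch}
Let $\Gamma_1$ be the pro-$2$ group with generators $\tau_1,\dots,\tau_b$ and relations $\tau_k^2=1$. The next lemma is a case of Harbater's patching construction \cite{Har}, in the rigid form of \cite{Liu}.

\begin{lemma}\label{patch}
There is a continuous surjection $\vartheta\colon\pi\to\Gamma_1$ with the following property. For each finite quotient $G$ of $\Gamma_1$, the corresponding pointed $G$-cover has a model over $\QQ_2$ that is trivial above $|z|_2<1$. Its inertia groups over $k\pm4b$ are conjugate to $\langle\tau_k\rangle$.
\end{lemma}

\begin{proof}
Since $b$ is a power of two, the closed discs $D_k\coloneqq\{|t-k|_2\leq1/b\}$, for $1\leq k\leq b$, are pairwise disjoint. Let $W$ be the complement in $\PP^1_{\QQ_2}$ of the open discs $|t-k|_2<1/b$. It is a geometrically connected affinoid containing $|z|_2<1$.

Let $\widetilde D_k\to D_k$ be the double cover $y^2=\Delta_k$, which is branched at $k\pm4b$. On the circle $W\cap D_k$ we have $\Delta_k=(t-k)^2(1-4x)$, where $x=4b^2/(t-k)^2$ has absolute value $1/4$. Since $\sqrt{1-4x}\in\ZZ[[x]]$, this gives a trivialization of $\widetilde D_k$ over the circle.

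Given $G$, form the $G$-cover of $D_k$ induced from $\widetilde D_k$ along the map $\ZZ/2\ZZ\to G$ with image $\langle\tau_k\rangle$. Use the trivializations to glue these covers to $W\times G$. By rigid GAGA, the result is an algebraic $G$-cover of $\PP^1_{\QQ_2}$, \'etale over $U$, with the stated inertia groups. It is geometrically connected because the $\tau_k$ generate $G$. We mark the point $(\infty,1)$. The construction is compatible with passing to quotients of $G$, so it defines $\vartheta$.
\end{proof}

\subsection{Descending to \texorpdfstring{$\QQ$}{Q}}\label{sec:descend}
The rational base point gives a decomposition $\pi_1(U,\infty)=\pi_1(U_{\overline\QQ},\infty)\rtimes G_\QQ$, and hence an action of $G_\QQ$ on $\pi$.

\begin{lemma}\label{action}
This action is trivial on the Frattini quotient of $\pi$, and it factors through $G_S$.
\end{lemma}

\begin{proof}
The Frattini quotient is dual to the group generated modulo squares by the functions $(t-e)/(t-e')$, where $e$ and $e'$ are roots of $\Delta$. These functions are defined over $\QQ$, which proves the first claim. The automorphisms of $\pi$ that are trivial on its Frattini quotient form a pro-$2$ group, so $G_\QQ$ acts through a pro-$2$ group. A prime $p\notin S$ is odd, and the roots of $\Delta$ and the base point remain distinct modulo $p$. By Grothendieck's specialization theorem \cite[Exp.~XIII]{SGA1}, inertia at $p$ acts trivially on $\pi$.
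\end{proof}

Let $\Gamma_2$ be the quotient of $\Gamma_1$ by the normal subgroup generated by the $(2b-1)s$ elements
\[
\vartheta\big(x_m^{-1}\,\sigma_n(x_m)\big),\qquad 1\leq m\leq2b-1,\quad 1\leq n\leq s.
\]
By Lemma~\ref{action} these lie in the Frattini subgroup, so $\Gamma_2$ has Frattini quotient $(\ZZ/2\ZZ)^b$. The surjection $\pi\to\Gamma_2$ is invariant under each $\sigma_n$, and hence under $G_\QQ$. It therefore extends to a homomorphism
\begin{equation}\label{arith}
\pi_1(U,\infty)\longrightarrow\Gamma_2
\end{equation}
that is trivial on the factor $G_\QQ$.

\begin{lemma}\label{admissible}
Let $G$ be a finite quotient of $\Gamma_2$ with Frattini quotient $(\ZZ/2\ZZ)^b$. The $G$-cover of $\PP^1_\QQ$ defined by \eqref{arith} is admissible.
\end{lemma}

\begin{proof}
The cover is geometrically connected, and its fiber over $\infty$ is rational. A pointed $G$-cover whose marked point is rational is determined by its geometric monodromy homomorphism. So over $\QQ_2$ our cover is the one in Lemma~\ref{patch}, which gives (A1) and (A3). The character of $G$ that is nontrivial on $\tau_k$ and trivial on the other generators defines a double cover branched exactly at $k\pm4b$ and split at $\infty$. This double cover is $y^2=\Delta_k$, which gives (A2).
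\end{proof}

\subsection{Splitting the fibers}\label{sec:cut}
For a pro-$2$ group $H$, put $H^{(1)}\coloneqq H$ and $H^{(j+1)}\coloneqq(H^{(j)})^2[H^{(j)},H]$. We use the following form of the Golod--Shafarevich theorem. It is usually stated for the Zassenhaus filtration, whose $j$-th term contains $H^{(j)}$.

\begin{theorem}[Golod, Shafarevich, Vinberg \cite{Vin}; see {\cite[\S1]{HMR}}]\label{GS}
Let $H$ be a free pro-$2$ group of rank $b$. Let $\Gamma$ be its quotient by the normal subgroup generated by finitely many elements $w_m\in H^{(j_m)}$, where $j_m\geq2$. If $1-b\eta+\sum_m\eta^{j_m}<0$ for some $0<\eta<1$, then $\Gamma$ is infinite.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{tower}]
Restricting \eqref{arith} to the rational point $t_i$ gives a homomorphism $\phi_i\colon G_\QQ\to\Gamma_2$, defined up to conjugacy. It describes the Galois action on the fibers over $t_i$. All prime factors of $\Delta(t_i)$ lie in $S$. By Lemma~\ref{admissible} and Lemma~\ref{integral}(2), the map $\phi_i$ is unramified outside $S$, so it factors through $G_S$.

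Let $j\geq2$. The subgroup $G_S^{(j)}$ is open in $G_S$, and it is normally generated by at most $(s+1)^j$ elements. Indeed, if some elements $w$ normally generate $G_S^{(j)}$, then the elements $w^2$ and $[w,\sigma_n]$ normally generate $G_S^{(j+1)}$.

Let $\Gamma_3$ be the quotient of $\Gamma_2$ by the normal subgroup generated by the groups $\phi_i(G_S^{(j)})$, for $1\leq i\leq M$. These groups lie in $\Gamma_2^{(j)}$. So $\Gamma_3$ is a quotient of a free pro-$2$ group $H$ of rank $b$ by
\begin{itemize}
\item $b+(2b-1)s\leq2b(s+1)$ relations in $H^{(2)}$, and
\item at most $M(s+1)^j$ relations in $H^{(j)}$.
\end{itemize}
Take $\eta=2/b$. By \eqref{small}, the expression in Theorem~\ref{GS} is at most
\[
-1+\frac{8(s+1)}{b}+M\Big(\frac{2(s+1)}{b}\Big)^j\leq-1+\frac{8}{100}+\frac{M}{50^j}.
\]
Fix $j$ so large that this is negative. Then $\Gamma_3$ is infinite, and its Frattini quotient is $(\ZZ/2\ZZ)^b$.

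Since $\Gamma_3$ is an infinite pro-$2$ group, its Frattini subgroup is the first term of an infinite descending chain of open normal subgroups of $\Gamma_3$, each of index $2$ in the one before. By Lemma~\ref{admissible}, the corresponding covers $Y_N$ are admissible. The group $G_S^{(j)}$ acts trivially on their fibers over every $t_i$, so we may take $K_0$ to be its fixed field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{towerthm}]
Take $\mu\geq A$, $K=K_0$, and $X_n=Y_{2^{b+n}}$. The maps $X_{n+1}\to X_n$ are \'etale by (A1). The $M2^b=\mu b2^b$ points of $X_0$ above the $t_i$ split completely in the tower, and $2\leq g_0\leq b2^b$ by \eqref{genus}.
\end{proof}

\section{Small functions on admissible covers}\label{sec:small}

In this section $Y$ is any admissible cover, of degree $N$. The constants $c_1,c_2,\dots$ depend only on $b$. Their independence of $N$ is the point of the section.

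Let $R_D$ be the group of $u\in R$ with poles of order at most $D$ along $F$. For $u\in R_D$, use Lemma~\ref{integral}(4) to write
\[
z^Du_\nu=\sum_{m\geq0}a_{\nu,m}z^m,\qquad a_{\nu,m}\in\ZZ.
\]
The cover is unramified over the complex disc $|z|<1/(5b)$, so it is trivial there and these series converge. With $r\coloneqq1/(80b)$, define
\[
\|u\|_D\coloneqq\max_\nu\sum_{m\geq0}|a_{\nu,m}|r^m,\qquad\lead_D(u)\coloneqq(a_{1,0},\dots,a_{N,0})\in\ZZ^N.
\]
We have $\|uv\|_{D+D'}\leq\|u\|_D\|v\|_{D'}$, and leading vectors multiply coordinatewise. Moreover, if $P\in Y(\CC)$ and $t(P)\in[80b,\infty)$, then
\begin{equation}\label{values}
u(P)\in\RR\qquad\text{and}\qquad|u(P)|\leq\|u\|_D\,t(P)^D.
\end{equation}

Put $d\coloneqq b-2$. We will prove the following.

\begin{proposition}\label{supports}
There is a constant $c_1$ such that, for every integer $0\leq n\leq N/4$, there is $u\in R_{2d}$ with $\|u\|_{2d}\leq c_1$ whose leading vector $\lead_{2d}(u)$ has exactly $n$ nonzero entries.
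\end{proposition}

\subsection{The lattice of integral differentials}
By (A2), the ring $R$ contains a square root $y$ of $\Delta$. The differential $dt/y$ has divisor $dF$. Hence $u\mapsto\omega_u\coloneqq u\,dt/y$ identifies $R_d$ with a lattice of rank $g_Y$ in $H^0(Y,\Omega^1)\otimes\RR$. At $\infty_\nu$ we have
\begin{equation}\label{omega}
\omega_u=-\frac{z^du_\nu}{z^by_\nu}\,dz,\qquad z^by_\nu\in\pm1+z\ZZ[[z]].
\end{equation}
So this lattice consists of the regular differentials over $\QQ$ whose expansions all lie in $\ZZ[[z]]\,dz$. We give $R_d\otimes\RR$ the Euclidean structure
\[
\langle u,v\rangle\coloneqq\frac{\sqrt{-1}}{2}\int_{Y(\CC)}\omega_u\wedge\overline{\omega_v}.
\]

\begin{theorem}[Bost; see {\cite[Appendix]{GR}}]\label{bost}
There is an absolute constant $c_0$ such that every abelian variety of dimension $g$ over a number field has stable Faltings height at least $-c_0g$.
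\end{theorem}

\begin{lemma}\label{covolume}
The covolume of $R_d$ is at most $c_2^N$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the N\'eron model over $\ZZ$ of the Jacobian of $Y$. By the N\'eron mapping property, the Abel--Jacobi map based at $\infty_1$ extends to the smooth locus of $\cY$. By Lemma~\ref{integral}(1), that locus contains the sections through the $\infty_\nu$, and $z$ is an \'etale coordinate along them. Hence the invariant differentials of $\mathcal J$ pull back to a sublattice of $R_d$ of full rank.

The covolume of this sublattice is $e^{-h}$, where $h$ is the Faltings height of the Jacobian over $\QQ$, in Faltings' normalization. Since $h$ is at least the stable height, Theorem~\ref{bost} bounds the covolume by $e^{c_0g_Y}$. Finally, $g_Y\leq bN/2$ by \eqref{genus}.
\end{proof}

\subsection{Counting lattice points in a box}
We use two classical inequalities. \v{S}id\'ak's inequality \cite{Sid} states that $\Pr(|X_i|\leq\beta_i\text{ for all }i)\geq\prod_i\Pr(|X_i|\leq\beta_i)$ for any centered Gaussian vector $(X_i)$. Van der Corput's theorem \cite[\S7]{GL} implies that a symmetric convex body of volume $V$ in $\RR^n$ contains at least $V/(2^n\det\Lambda)$ points of any lattice $\Lambda$.

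\begin{lemma}\label{count}
For every $T\geq1$, at least $c_3^{-N}T^{g_Y}$ elements $u\in R_d$ satisfy $\|u\|_d\leq T$.
\end{lemma}

\begin{proof}
On the disc $|z|\leq8r=1/(10b)$ we have $|z^by_\nu|^2=|z^{2b}\Delta|\leq(3/2)^{2b}$. Integrating \eqref{omega} over this disc, on the sheet through $\infty_\nu$, gives
\[
\langle u,u\rangle\geq(2/3)^{2b}\sum_{m\geq0}\frac{(8r)^{2m+2}}{m+1}\,|a_{\nu,m}|^2.
\]
So the linear functional $a_{\nu,m}$ on $R_d\otimes\RR$ has norm at most $c_4(4r)^{-m}$.

Consider the box
\[
\cK\coloneqq\{u\in R_d\otimes\RR\mid|a_{\nu,m}|\leq\tfrac12(2r)^{-m}\text{ for all }\nu,m\}.
\]
Every $u\in\cK$ has $\|u\|_d\leq1$. Let $Z$ be a standard normal variable. By \v{S}id\'ak's inequality and a passage to the limit, the standard Gaussian measure of $\cK$ is at least
\[
\Big(\prod_{m\geq0}\Pr\big(|Z|\leq2^{m-1}/c_4\big)\Big)^N.
\]
The infinite product is positive and depends only on $b$. The Gaussian density is at most $1$, so the same quantity bounds the volume of $\cK$ from below. Now apply van der Corput's theorem to $T\cK$, using Lemma~\ref{covolume} and $g_Y\leq bN/2$.
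\end{proof}

\subsection{Counting leading vectors}

\begin{lemma}\label{leadrank}
The map $\lead_d\colon R_d\to\ZZ^N$ has rank at least $0.95N$.
\end{lemma}

\begin{proof}
The kernel corresponds to the differentials that vanish on $F$. By Riemann--Roch the rank is $N-m$, where $m\coloneqq\dim|F|$. Suppose that $m>N/20$.

The system $|F|$ contains the fibers of $t$, so it defines a morphism $Y\to\PP^m$. The function field of the image contains $t$ and is stable under $G$. It is therefore the function field of $Y'=Y/H$ for a normal subgroup $H$ of $G$. The image is a nondegenerate curve of degree $N'=N/\#H$. Hence $N'\geq m$ and $\#H<20$. Castelnuovo's bound \cite[Ch.~III]{ACGH} gives
\[
g(Y')\leq\frac{(N'-1)^2}{2(m-1)}\leq\frac{N'^2}{m}<20N'.
\]

On the other hand, by (A2), inertia generators over roots of different polynomials $\Delta_k$ are distinct. So for at least $b-19$ values of $k$, the Galois cover $Y'\to\PP^1$ is ramified over both roots of $\Delta_k$. Riemann--Hurwitz gives $2g(Y')-2\geq(b-21)N'$. As $b\geq128$, this is a contradiction.
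\end{proof}

\begin{lemma}\label{leadcount}
For every $T\geq1$, the set $V_T\coloneqq\{\lead_d(u)\mid u\in R_d,\ \|u\|_d\leq T\}$ has at least $c_5^{-N}T^{0.95N}$ elements.
\end{lemma}

\begin{proof}
Let $k$ be the rank of the kernel of $\lead_d$. Then $g_Y-k\geq0.95N$ by Lemma~\ref{leadrank}. If $a_{\nu,m}=0$ for all $\nu$ and all $m\leq d$, then $u$ has no poles and vanishes on $F$, so $u=0$. Hence some $k$ of the integer coordinates $a_{\nu,m}$ with $m\leq d$ determine an element of the kernel. It follows that the kernel has at most $(5Tr^{-d})^k$ elements of norm at most $2T$.

This bounds the number of $u$ with $\|u\|_d\leq T$ and a given leading vector. Divide the bound of Lemma~\ref{count} by it, and use $k\leq bN/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{supports}]
Fix an integer $T$, depending only on $b$, so large that $Q\coloneqq2T+1$ satisfies $Q\geq2^{100}$ and $c_5^{-1}T^{0.95}\geq Q^{0.9}$. By Lemma~\ref{leadcount}, the set $V_T\subseteq\{-T,\dots,T\}^N$ has at least $Q^{0.9N}$ elements. Lemma~\ref{shatter} in the appendix then gives $u_1,u_2,u_3,u_4\in R_d$, each of norm at most $T$, such that the coordinatewise product of $\lead_d(u_1-u_2)$ and $\lead_d(u_3-u_4)$ has exactly $n$ nonzero entries. Take $u=(u_1-u_2)(u_3-u_4)$ and $c_1=4T^2$.
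\end{proof}

\section{Curves of every genus}\label{sec:genus}

Fix $K_0$ and the tower of Proposition~\ref{tower}. Let $g>9b2^b$. Let $N$ be the power of two with
\begin{equation}\label{N}
9bN\leq g-1<18bN,
\end{equation}
and put $Y\coloneqq Y_N$. We call the $MN$ points of $Y(K_0)$ above $t_1,\dots,t_M$ the \emph{marked points}. We will construct a double cover of $Y$ of genus $g$ in which the marked points split over a field independent of $g$.

\subsection{A function with prescribed degree and few values}

\begin{lemma}\label{Phi}
There are a constant $c_6$ and a finite set $\cE\subset\cO_{K_0}\setminus\{0\}$, both independent of $g$, and a function $\Phi\in R$ such that:
\begin{enumerate}
\item at each $\infty_\nu$, the function $\Phi$ has a pole of even order $e_\nu$, whose leading coefficient is an integer in $[1,c_6]$;
\item $\frac12\sum_\nu e_\nu=g-1-(b-1)N$;
\item and $\Phi(P)\in\cE$ for every marked point $P$.
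\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{N} we can write $g-1=(9b-17+m)N+n$ with $17\leq m<9b+17$ and $0\leq n<N$. Write $n=n_1+n_2+n_3+n_4$ with $0\leq n_j\leq N/4$. By Proposition~\ref{supports}, choose $v_j\in R_{2d}$ with $\|v_j\|_{2d}\leq c_1$ whose leading vector has exactly $n_j$ nonzero entries. Put
\[
\Phi\coloneqq t^{2m}\prod_{j=1}^4\big(t^{4d}+t^2v_j^2\big).
\]
Let $a_{\nu,0}$ and $a_{\nu,1}$ be the first two coefficients of $v_j$ at $\infty_\nu$. If $a_{\nu,0}\neq0$, the $j$-th factor has a pole of order $4d+2$ there, with leading coefficient $a_{\nu,0}^2$. Otherwise it has a pole of order $4d$, with leading coefficient $1+a_{\nu,1}^2$. This proves (1), and it gives
\[
\tfrac12\textstyle\sum_\nu e_\nu=(m+8d)N+n=g-1-(b-1)N.
\]

If $P$ is marked, then $\Phi(P)\in\cO_{K_0}$ because $\Phi\in R$. Each complex conjugate of $\Phi(P)$ is the value of $\Phi$ at a complex point above some $t_i$. By \eqref{values} these values are real and positive, and they are bounded in terms of $b$ and $M$. Only finitely many elements of $\cO_{K_0}$ have all their conjugates so bounded, which proves (3).
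\end{proof}

\subsection{The double cover}
Choose distinct primes $\ell,p_1,\dots,p_M\notin S$ that exceed $c_6$ and divide the norm of no element of $\cE$. Put $\kappa\coloneqq p_1\cdots p_M$, and choose an integer $a$ with $a\equiv t_i\pmod{p_i}$ for all $i$. Define
\[
K_1\coloneqq K_0\Big(\sqrt{\ell(t_i-a)^2\varepsilon+\kappa^2}\;:\;1\leq i\leq M,\ \varepsilon\in\cE\Big).
\]
We make these choices once, independently of $g$. In particular, $K_1$ is a number field independent of $g$. Now put
\[
f\coloneqq\ell\,(t-a)^2\,\Phi+\kappa^2\in R.
\]

\begin{lemma}\label{double}
The equation $w^2=f$ defines a double cover $C\to Y$, where $C$ is a curve of genus $g$ over $\QQ$. Above every marked point $P$ there is a point $\widetilde P\in C(K_1)$.
\end{lemma}

\begin{proof}
The function $f$ has a pole of even order $e_\nu+2$ at $\infty_\nu$, and no other poles. The series $z^{e_\nu+2}f_\nu\in\ZZ[[z]]$ is congruent to $\kappa^2z^{e_\nu+2}$ modulo $\ell$, and its constant term is divisible by $\ell$ exactly once. By Weierstrass preparation, it is a unit of $\ZZ_\ell[[z]]$ times an Eisenstein polynomial of degree $e_\nu+2$.

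By Lemma~\ref{integral}(1), the function $f$ therefore has $e_\nu+2$ distinct zeros in the $\ell$-adic residue disc of $\infty_\nu$, and these $N$ discs are disjoint. This accounts for all the zeros of $f$, so they are all simple. Hence $C$ is geometrically connected, and by \eqref{genus} and Lemma~\ref{Phi}(2),
\[
2g(C)-2=2(b-2)N+\sum_\nu(e_\nu+2)=2g-2.
\]
Finally, $f(P)$ is a square in $K_1$ by Lemma~\ref{Phi}(3).
\end{proof}

\subsection{Independence of the points}
Fix one point $\widetilde P$ above each marked point $P$. Modulo $p_i$, the curve $C$ has a node at each marked point above $t_i$. These nodes restrict the relations among the $\widetilde P$.

\begin{lemma}\label{parity}
Suppose that $\sum_Pm_P\widetilde P$ is a principal divisor on $C$. Then, for each $i$, the integers $m_P$ with $t(P)=t_i$ all have the same parity.
\end{lemma}

\begin{proof}
Let $p=p_i$. Embed $K_1$ in $\CC_p$, and let $\cO$ be the valuation ring of $\CC_p$. By Lemma~\ref{integral}(3), the special fiber of $\Spec(R[1/\Delta]\otimes\cO)$ is integral, so it defines an absolute value $|\cdot|_0$ on $\CC_p(Y)$. Let $|\cdot|_+$ and $|\cdot|_-$ be the extensions of $|\cdot|_0$ to $\CC_p(C)$. They may coincide, and the involution $w\mapsto-w$ exchanges them.

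Let $P$ be a marked point above $t_i$. By Lemma~\ref{integral}(2), the function $x\coloneqq t-a$ identifies the residue disc of $P$ with $\{|x|<1\}$. This disc contains no other marked point, since the $t_j$ are distinct modulo $p$. By the choice of $p$, the expansion of $\ell\Phi$ on the disc is a unit of $\cO[[x]]$. As $p$ is odd, it has a square root $\psi\in\cO[[x]]^\times$. Then $x\psi$ is another coordinate on the disc, and the equation of $C$ becomes
\[
(w+x\psi)(w-x\psi)=\kappa^2.
\]
Thus $\xi\coloneqq w+x\psi$ identifies the preimage of the disc in $C$ with the open annulus $|p|^2<|\xi|<1$. The involution acts by $\xi\mapsto-\kappa^2/\xi$ and exchanges the two ends. At $\widetilde P$ we have $|x|\leq|p|$, and hence $|w|\leq|p|$. Both factors $w\pm x\psi$ then have absolute value at most $|p|$, so $|\xi(\widetilde P)|=|p|$.

As $\varrho\to1$, the Gauss norms of the circles $|\xi|=\varrho$ converge to an absolute value on $\CC_p(C)$. Its restriction to $\CC_p(Y)$ is the limit of the Gauss norms of the circles $|x|=\varrho$. This restriction is $|\cdot|_0$, because a nonzero function on the integral special fiber has a nonzero expansion at the reduction of $P$. Consequently the two ends of the annulus give $|\cdot|_+$ and $|\cdot|_-$, in some order.

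Now let $h$ be a function with divisor $\sum_Pm_P\widetilde P$. On the annulus, $h\,(\xi-\xi(\widetilde P))^{-m_P}$ has no zeros or poles. It therefore has the form $c\,\xi^n(1+\delta)$ with $c\in\CC_p^\times$, $n\in\ZZ$, and $|\delta|<1$ everywhere. The absolute value of $h$ thus tends to $|c|$ at the outer end and to $|c|\,|p|^{2n+m_P}$ at the inner end. Hence
\[
2n+m_P=\pm\frac{\log|h|_+-\log|h|_-}{\log|p|}.
\]
Up to sign, the right side does not depend on $P$. So the parity of $m_P$ does not depend on $P$.
\end{proof}

\begin{proposition}\label{rank}
We have $\rho(C/K_1)\geq MN-M-1-2g$.
\end{proposition}

\begin{proof}
Let $\Lambda\cong\ZZ^{MN-1}$ be the group of divisors of degree zero supported on the points $\widetilde P$. Let $\Lambda'$ be its image in the Jacobian of $C$. By Lemma~\ref{parity}, the principal divisors span a subspace of dimension at most $M$ in $\Lambda/2\Lambda\subseteq\FF_2^{MN}$. Hence $\dim\Lambda'/2\Lambda'\geq MN-1-M$. This dimension equals the rank of $\Lambda'$ plus $\dim\Lambda'[2]$, and $\dim\Lambda'[2]\leq2g$.
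\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\mu\geq36(A+2)$. For $g>9b2^b$, let $C$ be the curve of Lemma~\ref{double}. By \eqref{N} we have $g\leq18bN$. Since $N\geq4$, Proposition~\ref{rank} gives
\[
\rho(C/K_1)\geq\frac{MN}{2}-2g=\frac{\mu bN}{2}-2g\geq\Big(\frac{\mu}{36}-2\Big)g\geq Ag.
\]

For each of the finitely many remaining $g\geq1$, choose any curve $C$ of genus $g$ over $\QQ$. The group of $\overline\QQ$-points of its Jacobian has infinite rank \cite{FJ}, and it is generated by differences of points of $C(\overline\QQ)$. So $\rho(C/L)\geq Ag$ for some number field $L$. Let $K$ be the compositum of $K_1$ and these finitely many fields.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{infinite}]
Let $K$ be the field that Theorem~\ref{main} provides for the constant $8A$. Given $g\geq8$, put $h\coloneqq\lfloor g/4\rfloor$, so that $h\geq2$ and $h\geq g/8$. Choose a curve $X$ of genus $h$ with $\rho(X/K)\geq8Ah\geq Ag$, and a point $P\in X(K)$.

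Put $m\coloneqq g-2h+1\geq2h+1$. The divisor $2mP$ is very ample, so it is linearly equivalent to infinitely many reduced effective divisors over $K$. Each of these is the branch locus of a double cover $C\to X$ over $K$, and $C$ has genus $2h-1+m=g$. Pullback from the Jacobian of $X$ to that of $C$ has finite kernel, so the latter has rank at least $Ag$. By de Franchis's theorem, a given curve has only finitely many nonconstant maps to $X$ over $\overline\QQ$. Hence these covers fall into infinitely many geometric isomorphism classes.
\end{proof}

\section{Appendix}
We prove the combinatorial lemma used in Proposition~\ref{supports}. The first part of the argument is Natarajan's generalization \cite{Nat} of the Sauer--Shelah lemma, proved here by Pajor's induction.

\begin{lemma}\label{shatter}
Let $\Sigma$ be a set with $Q\geq2^{100}$ elements, and let $V\subseteq\Sigma^N$ have at least $Q^{0.9N}$ elements. For every integer $0\leq n\leq N/4$ there are $v,v',w,w'\in V$ such that exactly $n$ indices $\nu$ satisfy both $v_\nu\neq v'_\nu$ and $w_\nu\neq w'_\nu$.
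\end{lemma}

\begin{proof}
A \emph{cube} is a possibly empty set of indices $I$, together with a two-element set $\Sigma_\nu\subseteq\Sigma$ for each $\nu\in I$. We say that $V$ \emph{shatters} the cube if every element of $\prod_{\nu\in I}\Sigma_\nu$ is the restriction of an element of $V$.

We claim that any subset $V$ of $\Sigma^N$ shatters at least $\#V$ cubes. This is clear for $N=0$. For $N\geq1$, slice $V$ according to the last coordinate and apply induction to each slice. A cube in the first $N-1$ coordinates that is shattered by exactly $k\geq1$ slices gives $1+\binom k2\geq k$ cubes shattered by $V$: the cube itself, and one extension for each pair of those slices. Summing over cubes proves the claim.

There are at most $2^NQ^{0.88N}\leq Q^{0.89N}$ cubes with $\#I\leq0.44N$. So our set $V$ shatters a cube with $\#I>0.44N$.

By the pigeonhole principle, some $Q^{0.9N-(N-\#I)}\geq Q^{0.34N}$ elements of $V$ agree outside $I$. At most $2^NQ^{N/4}\leq Q^{0.26N}$ vectors differ from a given one in at most $N/4$ places. Hence there are $w,w'\in V$ that differ exactly on a set $I'\subseteq I$ with $\#I'>N/4$.

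Choose $I''\subseteq I'$ with $\#I''=n$. Since the cube is shattered, there are $v,v'\in V$ whose restrictions to $I$ differ exactly on $I''$. These four vectors have the required property.
\end{proof}

\end{document}
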